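\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cg}{\check{\mathfrak{g}}}
\newcommand{\cb}{\check{\mathfrak{b}}}
\newcommand{\cG}{\check{G}}
\newcommand{\cB}{\check{B}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\dom}{\mathscr{P}^+}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Conv}{Conv}
\DeclareMathOperator{\Inv}{Inv}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Def}[Lem]{Definition}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem{Rmk}[Lem]{Remark}
\newtheorem{Prop}[Lem]{Proposition}

\title[Saturation for regular weights]{Saturation for tensor products with regular highest weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

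\section{Abstract} Let $\g$ be a simply-laced simple Lie algebra and let $\lambda,\mu,\nu$ be regular dominant integral weights with $\lambda+\mu-\nu$ in the root lattice. We prove that if $V(N\nu)$ is a component of $V(N\lambda)\otimes V(N\mu)$ for some $N\geq 1$, then $V(\nu)$ is a component of $V(\lambda)\otimes V(\mu)$. This establishes the saturation conjecture of Kapovich and Millson for regular weights, including the types $E_6$, $E_7$ and $E_8$. The proof works for any number of factors. It uses opers to produce a rational curve in the flag variety, and then the basic representation of the affine Kac-Moody Lie algebra to turn this curve into a nonzero invariant. We also obtain the saturation factor $2$ for regular weights in type $F_4$, and new families of components for tensor products of affine Lie algebra modules.

\section{Introduction}

Let $\g$ be a finite-dimensional simple Lie algebra over $\C$, with root lattice $Q$ and set of dominant integral weights $\dom$. Write $V(\lambda)$ for the irreducible module with highest weight $\lambda\in\dom$. Every component of $V(\lambda)\otimes V(\mu)$ has the form $V(\lambda+\mu-\beta)$ with $\beta\in Q$, and a basic problem is to decide which $\beta$ occur. When $\beta$ is a positive root, Kumar \cite{Ku1} showed that dominance of $\lambda+\mu-\beta$ suffices, under a regularity condition on $\lambda$ and $\mu$. Jeralds and Kumar \cite{JK} extended this to affine Lie algebras. In this paper we consider arbitrary $\beta$.

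For $\lambda_1,\dots,\lambda_s\in\dom$, set
$$
\Inv(\lambda_1,\dots,\lambda_s):=[V(\lambda_1)\otimes\cdots\otimes V(\lambda_s)]^{\g}.
$$
The asymptotic form of the problem is solved: the tuples for which $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$ are described by an explicit finite list of linear inequalities (cf. \cite{BK1}). Thus, the remaining question is that of {\it saturation}. A positive integer $d$ is a {\it saturation factor} if $\Inv(d\lambda_1,d\lambda_2,d\lambda_3)\neq0$ for every triple which satisfies these inequalities and has sum in $Q$.

Knutson and Tao \cite{KT} proved that $d=1$ is a saturation factor in type $A$, and Kapovich and Millson \cite{KM1} conjectured the same for all simply-laced $\g$. This was verified for $D_4$ in \cite{KKM} and for $D_5$, $D_6$ in \cite{Ki}; the recent preprint \cite{OAI} treats all of type $D$. For $E_6$, $E_7$ and $E_8$, the general theorem of \cite{KM2} gives the factors $36$, $144$ and $3600$.

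Call $\lambda\in\dom$ {\it regular} if it is positive on every simple coroot. Our main result is the following (cf. Theorem \ref{mainthm}).

\vskip1ex
\noindent
{\bf Theorem I.} {\it Let $\g$ be simply-laced, and let $\lambda_1,\dots,\lambda_s$ $(s\geq2)$ be regular dominant weights with sum in $Q$. If $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$, then
$$\Inv(\lambda_1,\dots,\lambda_s)\neq0.$$}

In particular, for regular $\lambda,\mu,\nu$, the root lattice condition and the inequalities of \cite{BK1} decide exactly when $V(\nu)\subset V(\lambda)\otimes V(\mu)$. The proof uses no previously known case of saturation. We do not settle the conjecture for singular weights in type $E$; Corollary \ref{shift} records what we obtain for them.

The proof has three parts. Let $\omega_1,\dots,\omega_\ell$ be the fundamental weights and $\rho$ their sum. First, a character identity shows that, under the hypothesis of Theorem I, $\bigotimes_aV(\lambda_a-\rho)$ has a component $V(\kappa)$ with $\kappa\leq(s-2)\rho$ (cf. Proposition \ref{small}). This step is a close relative of the formulas of Coquereaux--Zuber \cite{CZ} and Etingof--Rains \cite{ER}, which relate asymptotic multiplicities to averages of $\rho$-shifted ones. Second, we show that every weight of $V(\rho)$ is a sum $w_1\omega_1+\cdots+w_\ell\omega_\ell$ with $w_j$ in the Weyl group (cf. Proposition \ref{full}). By the existence of the PRV components, $V(\kappa)$ can then be replaced by a product of fundamental modules. Third, we remove these fundamental modules and restore the copies of $\rho$ by the following result, which needs no regularity assumption (cf. Theorem \ref{transfer}).

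\vskip1ex
\noindent
{\bf Theorem II.} {\it Let $\g$ be simply-laced, and let $\lambda_a,\mu_a\in\dom$ $(1\leq a\leq m)$ satisfy
$$\mu_a+\rho-\lambda_a\in\dom\ \text{ for all } a,\qquad \sum_a\lambda_a=2\rho+\sum_a\mu_a .$$
If $\Inv(\mu_1,\dots,\mu_m)\neq0$, then $\Inv(\lambda_1,\dots,\lambda_m)\neq0$.}
\vskip1ex

To prove Theorem II, we use the description of the spectrum of the Gaudin model by opers, due to Feigin, Frenkel and Reshetikhin \cite{FFR} and Frenkel \cite{Fr}. It provides a rational curve in the flag variety with ramification $\mu_1,\dots,\mu_m$. This curve forces a certain modification of the trivial principal bundle on $\PP^1$ to be trivial again. A level one conformal block then gives the required invariant. Detecting the triviality of a bundle by a generalized theta function is a well-known idea (cf. \cite{Fa}, \cite{Ku3}), and bundles on $\PP^1$ were used by Belkale \cite{Be} for saturation questions in type $A$.

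When $\g$ is not simply-laced, the same construction gives invariants for the Langlands dual Lie algebra. Applying it twice, we get the following (cf. Theorem \ref{F4}).

\vskip1ex
\noindent
{\bf Theorem III.} {\it Let $\g$ be of type $F_4$, and let $\lambda_1,\dots,\lambda_s$ $(s\geq2)$ be regular dominant weights. If $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$, then $\Inv(2\lambda_1,\dots,2\lambda_s)\neq0$.}
\vskip1ex

The factor given by \cite{KM2} in type $F_4$ is $144$. The factor $2$ is known in types $B$ and $C$ (\cite{BK2}, \cite{HS}) and in type $G_2$ (\cite{KM1}). Hence, {\it for triples of regular weights, the factor $1$ works in every simply-laced type and the factor $2$ works in every other type.}

Finally, we combine Theorem I with the Goddard--Kent--Olive action of the Virasoro algebra, in the form used in \cite{JK} (cf. Corollary \ref{affine}).

\vskip1ex
\noindent
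{\bf Corollary IV.} {\it Let $\lambda,\mu,\nu$ be dominant integral weights of the untwisted affine Lie algebra of a simply-laced $\g$. Suppose that $\lambda+\mu-\nu$ is a nonzero sum of simple roots whose support $J$ is a proper subdiagram, and that $\lambda,\mu,\nu$ are positive on the simple coroots indexed by $J$. If $V(N\nu)\subset V(N\lambda)\otimes V(N\mu)$ for some $N\geq1$, then $V(\nu-k\delta)\subset V(\lambda)\otimes V(\mu)$ for every integer $k\geq0$.}

\section{Simple Lie algebras (Notation and Preliminaries)}

Fix a Cartan subalgebra $\h\subset\g$, simple roots $\alpha_i$ and simple coroots $\alpha_i^\vee$, indexed by $I=\{1,\dots,\ell\}$ as in \cite{Bou}. We identify subsets of $I$ with subdiagrams of the Dynkin diagram. Let $W$ be the Weyl group, with longest element $w_0$, and put $\lambda^*=-w_0\lambda$. For $S\subset I$, set $\rho_S=\sum_{j\in S}\omega_j$. Thus, $\rho=\rho_I=\rho^*$ and $2\rho\in Q$. In the simply-laced case, we normalize the invariant form by $(\alpha_i|\alpha_i)=2$. By the {\it norm} of $\xi$ we mean $(\xi|\xi)$.

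For $\xi,\eta$ in the real span of the roots, we write $\xi\leq\eta$ if $\eta-\xi$ is a nonnegative {\it real} combination of simple roots. If both are dominant, this is equivalent to $\xi\in\Conv(W\eta)$. The set of weights of $V(\lambda)$ is
$$
\Pi(\lambda)=\Conv(W\lambda)\cap(\lambda+Q),
$$
and we put $\Pi^+(\lambda)=\Pi(\lambda)\cap\dom$.

By the Borel--Weil theorem, the tuples with $\Inv(\lambda_1,\dots,\lambda_s)\neq0$ form a semigroup. We also need the following theorem, which follows from the case of two factors by induction.

\begin{Thm}[PRV components; \cite{Ku2}, \cite{M}] \label{PRV}
Let $\mu_1,\dots,\mu_m\in\dom$ and $w_1,\dots,w_m\in W$. If $\kappa=\sum_aw_a\mu_a$ is dominant, then $V(\kappa)\subset V(\mu_1)\otimes\cdots\otimes V(\mu_m)$.
\end{Thm}

Let $\cg$ be the Langlands dual of $\g$. It has Cartan subalgebra $\h^*$, simple roots $\alpha_i^\vee$, Chevalley generators $e_i,f_i$, standard Borel subalgebra $\cb$ and fundamental weights $\check\omega_i$. Let $\cG\supset\cB$ be its adjoint group and Borel subgroup. An integral weight $\lambda$ of $\g$ defines a cocharacter $t\mapsto t^\lambda$ of $\cG$.

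Let $\langle\cdot,\cdot\rangle$ be the invariant form on $\cg$ for which the long roots have norm $2$. It induces a map $\iota:\h^*\to\h$. Explicitly, if $r\in\{1,2,3\}$ is the ratio of the norms of long and short roots, then
\begin{equation}\label{iota}
\iota(\omega_i)=\begin{cases}\check\omega_i&\text{if $\alpha_i^\vee$ is a long root of $\cg$},\\ r\,\check\omega_i&\text{otherwise.}\end{cases}
\end{equation}
{\it When $\g$ is simply-laced, we identify $\cg$ with $\g$, so that $\iota$ is the identity.}

\section{Existence of a small component}

In this section $\g$ is of arbitrary type.

\begin{Prop}\label{small}
Let $\lambda_1,\dots,\lambda_s$ $(s\geq2)$ be regular dominant weights with sum in $Q$, such that $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$. Then, there is $\kappa\in\Pi^+((s-2)\rho)$ with
$$V(\kappa)\subset V(\lambda_1-\rho)\otimes\cdots\otimes V(\lambda_s-\rho).$$
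\end{Prop}

\begin{proof}
Replacing $N$ by a multiple, we may assume that every coefficient of $2\rho/N$ in the basis of simple roots is less than $1$. Let $\chi_\xi$ be the character of $V(\xi)$, and let $\psi$ be the ring homomorphism $e^\gamma\mapsto e^{N\gamma}$. The Weyl character formula gives
\begin{equation}\label{steinberg}
\chi_{N\xi+(N-1)\rho}=\psi(\chi_\xi)\,\chi_{(N-1)\rho},\quad\text{for all }\xi\in\dom .
\end{equation}
Write $\prod_a\chi_{\lambda_a-\rho}=\sum_\kappa m_\kappa\chi_\kappa$. Using \eqref{steinberg} first for $\xi=\lambda_a-\rho$ and then for $\xi=\kappa$, we get
\begin{equation}\label{product}
\prod_{a=1}^s\chi_{N\lambda_a-\rho}=\sum_\kappa m_\kappa\,\psi(\chi_\kappa)\,\chi_{(N-1)\rho}^{\,s}=\sum_\kappa m_\kappa\,\chi_{N\kappa+(N-1)\rho}\,\chi_{(N-1)\rho}^{\,s-1}.
\end{equation}
Now, $V(N\lambda_a)\subset V(N\lambda_a-\rho)\otimes V(\rho)$. So, by the hypothesis and \eqref{product}, there is $\kappa$ with $m_\kappa>0$ such that
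$$
V(N\kappa+(N-1)\rho)\otimes V((N-1)\rho)^{\otimes(s-1)}\otimes V(\rho)^{\otimes s}
$$
has a nonzero invariant. The factors after the first are self-dual, so the first factor is a component of their product. Therefore,
$$
N\kappa+(N-1)\rho\leq(s-1)(N-1)\rho+s\rho,\quad\text{that is,}\quad (s-2)\rho-\kappa\geq-2\rho/N .
$$
On the other hand, $\kappa\in-s\rho+Q$, so $(s-2)\rho-\kappa\in Q$. Its coefficients are integers greater than $-1$, and hence they are nonnegative.
\end{proof}

\section{Weights of $V(\rho)$ as sums of extremal weights}\label{sums}

\begin{Def}
{\rm A subset $S\subset I$ is called {\it full} if $\Pi(\rho_S)\subset\sum_{j\in S}W\omega_j$. In particular, the empty set is full.}
\end{Def}

This section and the next are devoted to the following proposition. In type $A$ it is a case of the Gale--Ryser theorem.

\begin{Prop}\label{full}
If $\g$ is simply-laced or of type $F_4$, then $I$ is full.
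\end{Prop}

\begin{Cor}\label{fundamental}
Let $\g$ be as above and $n\geq0$. For every $\kappa\in\Pi^+(n\rho)$,
$$V(\kappa)\subset\left(V(\omega_1)\otimes\cdots\otimes V(\omega_\ell)\right)^{\otimes n}.$$
\end{Cor}

\begin{proof}
Since $V(n\rho)\subset V(\rho)^{\otimes n}$, the weight $\kappa$ is a sum of $n$ elements of $\Pi(\rho)$. Now, apply Proposition \ref{full} and Theorem \ref{PRV}.
\end{proof}

We enlarge a full set one node at a time. For $k\in I$ and $\lambda\in\dom$, consider the condition
\begin{equation}\label{step}
\kappa-\omega_k\in\Pi(\lambda)\quad\text{for all }\kappa\in\Pi^+(\lambda+\omega_k).
\end{equation}
If $S$ is full, $k\notin S$, and \eqref{step} holds for $\lambda=\rho_S$, then $S\cup\{k\}$ is full, by $W$-invariance.

{\it For the rest of this section, $\g$ is simply-laced.} For connected $J\subset I$, let $\theta_J$ be the highest root supported on $J$.

\begin{Def}
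{\rm A connected subset $J\ni k$ is {\it $k$-critical} if the coefficient of $\alpha_k$ in $\theta_J$ is at least $2$. Any connected set containing such a $J$ is again $k$-critical. A dominant weight is {\it $k$-critical} if it vanishes on $\alpha_j^\vee$ for all $j$ in some $k$-critical set.}
\end{Def}

The induction in the next lemma follows Stembridge's description of the dominance order \cite{St}.

\begin{Lem}\label{critical}
To prove \eqref{step}, it suffices to check it for $k$-critical $\kappa$.
\end{Lem}

\begin{proof}
We use descending induction on $\kappa\in\Pi^+(\lambda+\omega_k)$. If $(\kappa|\alpha_k)>0$, then $\kappa-\omega_k$ is dominant and lies in $\Pi^+(\lambda)$. Otherwise, let $J$ be the connected component of $k$ in $\{j:(\kappa|\alpha_j)=0\}$. We may assume that $J$ is not $k$-critical, that is, $(\omega_k|\theta_J)=1$.

Let $\beta=\lambda+\omega_k-\kappa$, and let $\beta'$ be the part of $\beta$ supported on $J$. For $j\in J$,
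$$(\beta'|\alpha_j)\geq(\beta|\alpha_j)=(\lambda+\omega_k|\alpha_j).$$
So, $\beta'$ is a nonzero dominant element of the root lattice of $J$, and hence $\beta'\geq\theta_J$. Further, $\kappa+\theta_J$ is dominant: if $j\notin J$ is adjacent to $J$, then $(\kappa|\alpha_j)\geq1$ and $(\theta_J|\alpha_j)\geq-1$. Thus, $\kappa+\theta_J\in\Pi^+(\lambda+\omega_k)$. By induction,
$$s_{\theta_J}(\kappa-\omega_k)=\kappa+\theta_J-\omega_k\in\Pi(\lambda).\qedhere$$
\end{proof}

For $J\subset I$, let $W_J$ be the corresponding parabolic subgroup of $W$, and let $\xi^J$ be the orthogonal projection of $\xi$ to the span of $\{\alpha_j\}_{j\in J}$. The $\omega_j^J$, for $j\in J$, are the fundamental weights of $J$.

\begin{Lem}\label{convex}
Suppose that $(\omega_k^J)^*\leq\lambda^J$ for every $k$-critical set $J$, where $*$ is taken in the root system of $J$. Then, \eqref{step} holds.
\end{Lem}

\begin{proof}
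Put $\Lambda=\lambda+\omega_k$ and fix a $k$-critical set $J_0$. Let $D$ be the polytope of real dominant $x\leq\Lambda$ which are orthogonal to $\alpha_j$ for all $j\in J_0$. By Lemma \ref{critical} and convexity, it is enough to show that $x-\omega_k\in\Conv(W\lambda)$ for every vertex $x$ of $D$.

Let $A$ be the support of $\Lambda-x$, and let $Z=\{j:(x|\alpha_j)=0\}$. We claim that $A\subset Z$. A node outside $A$ and adjacent to $A$ does not belong to $Z$. So, if $j\in A\setminus Z$, then $\omega_j^A$ is orthogonal to $\alpha_i$ for all $i\in Z$. Then, $x\pm\epsilon\omega_j^A\in D$ for small $\epsilon>0$, which is impossible for a vertex. This proves the claim, and it gives $x=\Lambda-\Lambda^Z$.

Let $J$ be the component of $k$ in $Z$. It contains $J_0$, so it is $k$-critical. By hypothesis, $-\omega_k^J\in\Conv(W_J\lambda^J)$. For every other component $J'$ of $Z$, we have $0\in\Conv(W_{J'}\lambda^{J'})$. Hence,
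$$x-\omega_k=(\lambda-\lambda^Z)-\omega_k^J\in(\lambda-\lambda^Z)+\Conv(W_Z\lambda^Z)=\Conv(W_Z\lambda).\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{full} in types $A$ and $D$]
In type $A$ there are no critical sets, so every subset of $I$ is full by Lemma \ref{critical}.

In type $D_\ell$ there are no critical sets for $k=\ell-1,\ell$, so $\{\ell-1,\ell\}$ is full. We add the other nodes in any order. A $k$-critical set $J$ has type $D_m$ with $m\geq4$, and it contains $\ell-1$ and $\ell$. In the standard coordinates for $D_m$, we have, for some $p\leq m-2$,
$$(\omega_k^J)^*=\epsilon_1+\cdots+\epsilon_p\leq\epsilon_1+\cdots+\epsilon_{m-1}=(\omega_{\ell-1}+\omega_\ell)^J\leq\rho_S^J .$$
So, Lemma \ref{convex} applies.
\end{proof}

\section{Exceptional types}

We now complete the proof of Proposition \ref{full}. The numerical data are taken from \cite{Bou}, Planches V--VIII. The diagram $E_\ell$ consists of the chain $1,3,4,\dots,\ell$, with the node $2$ attached to $4$. We first show that the set $\{1,2,\ell\}$ of end nodes is full. Note that every $2$-critical set contains $\{1,\dots,6\}$.

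\subsection{\bf $E_6$}
There are no critical sets for $k=1,6$, so $\{1,6\}$ is full. The only $2$-critical weight is $0$, and $-\omega_2\in\Pi(\omega_1+\omega_6)$ since $\omega_2$ is a root. By Lemma \ref{critical}, $\{1,2,6\}$ is full.

\subsection{\bf $E_7$}
The set $\{7\}$ is full, since $\omega_7$ is minuscule. The only $1$-critical weight is $0$, and it does not lie in $\omega_1+\omega_7+Q$. So, $\{1,7\}$ is full.

A $2$-critical $\kappa\in\Pi^+(\omega_1+\omega_2+\omega_7)$ has the form $a\omega_7$. Here $a$ is even since $\kappa\in Q$, and pairing with $\omega_7$ gives $3a/2\leq4$. So, $a=0$ or $2$. In both cases $\kappa-\omega_2$ has norm $7/2$. The only dominant weight of this norm is $\omega_2$, and $\omega_2\in\Pi(\omega_1+\omega_7)$. Hence, $\{1,2,7\}$ is full.

\subsection{\bf $E_8$}
Put $\lambda=\omega_1+\omega_8$. The dominant weights of norm at most $10$ are
$$0,\ \omega_8,\ \omega_1,\ \omega_7,\ 2\omega_8,\ \omega_2,\ \lambda,\quad\text{of norms}\quad0,\ 2,\ 4,\ 6,\ 8,\ 8,\ 10 .$$
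All of them are $\leq\lambda$, so $\Pi(\lambda)$ consists of the elements of $Q$ of norm at most $10$. As $\alpha$ runs over the roots, $(\omega_1|\alpha)$ takes the values $-2,\dots,2$, and $\omega_1+\alpha$ has the norms $2,4,6,8,10$. When the norm is $8$, we have $(\omega_1+\alpha|\alpha)=3$, so $\omega_1+\alpha\notin2Q$. Therefore,
\begin{equation}\label{E8}
\Pi(\lambda)\setminus2Q\subset W\omega_1+W\omega_8 .
\end{equation}

A $2$-critical $\kappa\in\Pi^+(\lambda+\omega_2)$ has the form $a\omega_7+b\omega_8$, and pairing with $\omega_8$ gives $3a+2b\leq7$. The norm of $\kappa-\omega_2$ is
$$6a^2+6ab+2b^2-12a-6b+8 .$$
Its values are $8,4,4,8$ for $a=0$; they are $2,4,10$ for $a=1$; and the value is $8$ for $a=2$. By Lemma \ref{critical}, $\kappa-\omega_2\in\Pi(\lambda)$ for every $\kappa\in\Pi^+(\lambda+\omega_2)$.

If $\kappa-\omega_2\notin2Q$, then $\kappa\in W\omega_1+W\omega_2+W\omega_8$ by \eqref{E8}. Otherwise, $\kappa=\omega_2+2\alpha$, where $\alpha$ is a root or zero. The highest root $\theta$ is a sum of three roots $\gamma$ with $(\omega_2|\gamma)=1$. Since $(\alpha|\theta)\leq2$, one of them satisfies $(\alpha|\gamma)\leq0$. Then,
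$$\kappa=s_\gamma\omega_2+(2\alpha+\gamma),$$
where $2\alpha+\gamma$ has norm at most $10$ and is not in $2Q$. By \eqref{E8} again, $\{1,2,8\}$ is full.

\subsection{\bf The remaining nodes of $E_\ell$}
We add the nodes $k=\ell-1,\ell-2,\dots,5$, then $k=3$, and finally $k=4$, using Lemma \ref{convex} each time.

Suppose first that $k\neq4$. Put $k'=k+1$ if $k\geq5$, and $k'=1$ if $k=3$. Both $2$ and $k'$ have already been added. A $k$-critical set $J$ has type $D$ or $E$, so it contains $2$. It also contains $k'$, since otherwise $k$ is a minuscule end node of $J$. It therefore suffices to show, in the root system of $J$, that
\begin{equation}\label{arm}
\omega_2^J+\omega_{k'}^J-(\omega_k^J)^*\geq0 .
\end{equation}
If $J$ has type $D_m$, the left side is $\frac12(\epsilon_1+\cdots+\epsilon_m)-\epsilon_p$ with $2\leq p\leq m-2$. This pairs nonnegatively with every fundamental weight of $D_m$, so \eqref{arm} holds. If $J$ has type $E_m$, the coefficients of the left side in the basis of simple roots are listed in Table \ref{table}.

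\begin{table}[h!]
\centering
\begin{tabular}{||c|c|c||}
\hline
$J$ & $k$ & $\omega_2^J+\omega_{k'}^J-(\omega_k^J)^*$\\
\hline
$E_6$ & $3$ & $(1,1,1,1,0,0)$\\
$E_6$ & $5$ & $(0,1,0,1,1,1)$\\
$E_7$ & $3$ & $\frac12(2,3,2,4,3,2,1)$\\
$E_7$ & $5$ & $(1,2,2,3,2,2,1)$\\
$E_7$ & $6$ & $(1,2,2,3,2,1,1)$\\
$E_8$ & $3$ & $(2,3,3,5,4,3,2,1)$\\
$E_8$ & $5$ & $(3,5,6,9,7,6,4,2)$\\
$E_8$ & $6$ & $(3,5,6,9,7,5,4,2)$\\
$E_8$ & $7$ & $(3,5,6,9,7,5,3,2)$\\
\hline
\end{tabular}
\caption{Critical sets of type $E$}
\label{table}
\end{table}

Now, let $k=4$. A critical set $J$ contains $2,3,5$, and $(\omega_4^J)^*=\omega_4^J$. Since $\omega_4^J$ has norm at least $2$, we get
$$(\omega_2+\omega_3+\omega_5)^J=2\omega_4^J-\alpha_4\geq\omega_4^J .$$
This proves Proposition \ref{full} in type $E$.

\subsection{\bf $F_4$}
We use the coordinates
$$\omega_1=(1,1,0,0),\quad\omega_2=(2,1,1,0),\quad\omega_3=\tfrac12(3,1,1,1),\quad\omega_4=(1,0,0,0),$$
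with the standard form. There is exactly one dominant weight of each norm $0,1,\dots,7$, namely $0$, $\omega_4$, $\omega_1$, $\omega_3$, $2\omega_4$, $\omega_1+\omega_4$, $\omega_2$ and $\omega_3+\omega_4$. These form $\Pi^+(\omega_3+\omega_4)$. The inner products of $\omega_3$ with $W\omega_4$ are $0,\pm\frac12,\pm1,\pm\frac32$. Hence,
\begin{equation}\label{F4base}
W\omega_3+W\omega_4=\Pi(\omega_3+\omega_4)\setminus\{0\}.
\end{equation}

We prove \eqref{step} for $(k,\lambda)=(1,\omega_3+\omega_4)$ and for $(k,\lambda)=(2,\omega_1+\omega_3+\omega_4)$, by descending induction on $\kappa$. As before, we may assume $\kappa(\alpha_k^\vee)=0$. Let $J$ be the component of $k$ in $\{j:\kappa(\alpha_j^\vee)=0\}$.

\begin{itemize}
\item $J\subset\{1,2\}$: As in Lemma \ref{critical}, $\kappa':=\kappa+\theta_J\leq\lambda+\omega_k$, and $\kappa'-\omega_k$ is $W$-conjugate to $\kappa-\omega_k$. The weight $\kappa'$ is dominant unless $2\in J$ and $\kappa'(\alpha_3^\vee)=-1$. In that case, either $s_3\kappa'=\kappa'+\alpha_3$ or $s_4s_3\kappa'=\kappa'+\alpha_3+\alpha_4$ is dominant. These reflections fix $\omega_k$. They also preserve the upper bound $\lambda+\omega_k$: if $\xi\leq\lambda+\omega_k$ and $\xi(\alpha_j^\vee)<0$, then $\alpha_j$ occurs in $\lambda+\omega_k-\xi$. So, the induction hypothesis applies.

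\item $3\in J$ and $k=1$: Here, $\kappa=b\omega_4$ with $b\leq3$. So, $\kappa-\omega_1=(b-1,-1,0,0)$ has norm at most $5$, and it lies in $\Pi(\lambda)$.

\item $3\in J$ and $k=2$: Here, $\kappa=a\omega_1+b\omega_4$, and $\kappa\leq\rho$ gives $a+b\leq5$ and $2a+b\leq8$. Up to order, the coordinates of $\kappa-\omega_2=(a+b-2,a-1,-1,0)$ are bounded in absolute value by those of $(3,2,1,0)=\omega_1+\omega_2\in\Pi(\lambda)$. Since $W$ contains all signed permutations, $\kappa-\omega_2\in\Pi(\lambda)$.
\end{itemize}

By \eqref{F4base}, every $\kappa\in\Pi^+(\omega_1+\omega_3+\omega_4)$ other than $\omega_1$ lies in $\omega_1+W\omega_3+W\omega_4$. Also, $\omega_1=s_1\omega_1+\alpha_1$, with $\alpha_1\in W\omega_3+W\omega_4$. So, $\{1,3,4\}$ is full, and hence so is $I$. This completes the proof of Proposition \ref{full}. \qed

\section{Opers and curves in the flag variety}\label{opers}

In this section and the next, $\g$ is of arbitrary type. Fix distinct points $x_1,\dots,x_m\in\C\subset\PP^1$. Put $X=\PP^1\setminus\{x_1,\dots,x_m\}$, and let $t_a=z-x_a$ be the local coordinate at $x_a$.

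A {\it $\cG$-oper} on $X$ is a principal $\cG$-bundle with a connection and a reduction to $\cB$, with the following property. In any local trivialization of the $\cB$-bundle, the connection has the form
$$\partial_t+\sum_{i\in I}u_i(t)f_i+v(t),$$
where the $u_i$ are nowhere zero and $v$ takes values in $\cb$.

We use the following theorem of Frenkel (\cite{Fr}, based on \cite{FFR}; see also \cite{Ry}). The oper in it is the joint eigenvalue of the Gaudin algebra on any eigenvector in $\Inv(\mu_1,\dots,\mu_m)$. It is regular at $\infty$ because the highest weight attached to $\infty$ is zero.

\begin{Thm}\label{gaudin}
If $\Inv(\mu_1,\dots,\mu_m)\neq0$, then there is a $\cG$-oper on $X$ with regular singularities and trivial monodromy, which on the formal punctured disc at each $x_a$ is $\cB$-gauge equivalent to
\begin{equation}\label{local}
\partial_{t_a}+\sum_{i\in I}t_a^{\mu_a(\alpha_i^\vee)}f_i+v_a(t_a),\quad\text{for some }v_a\in\cb[[t_a]].
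\end{equation}
\end{Thm}

Let $\cL_i$ be the line bundle on $\cG/\cB$ associated to the character $-\alpha_i^\vee$ of $\cB$. The $\cB$-submodule $(\cb\oplus\bigoplus_i\C f_i)/\cb$ of $\cg/\cb$ realizes $\bigoplus_i\cL_i$ as a subbundle of the tangent bundle.

\begin{Def}
{\rm A morphism $\varphi:\PP^1\to\cG/\cB$ is called {\it horizontal} if its differential takes values in $\bigoplus_i\cL_i$. We denote the components of the differential by $d_i\varphi\in H^0(\PP^1,\Omega^1\otimes\varphi^*\cL_i)$.}
\end{Def}

\begin{Cor}\label{curve}
If $\Inv(\mu_1,\dots,\mu_m)\neq0$, then there is a horizontal $\varphi$ such that each $d_i\varphi$ has divisor $\sum_a\mu_a(\alpha_i^\vee)\,x_a$. In particular,
\begin{equation}\label{degree}
\deg\varphi^*\cL_i=\Big(2\rho+\sum_a\mu_a\Big)(\alpha_i^\vee),\quad\text{for all }i\in I.
\end{equation}
\end{Cor}

\begin{proof}
The connection of Theorem \ref{gaudin} has regular singularities and trivial monodromy, so it has an algebraic flat trivialization over $X$. In this trivialization the $\cB$-reduction is a morphism $X\to\cG/\cB$, which extends to a morphism $\varphi$ on $\PP^1$. If $h$ is a local lift of $\varphi$ to $\cG$, then the connection in the frame $h$ is $\partial_t+h^{-1}h'$. So, $\varphi$ is horizontal, and the $d_i\varphi$ have no zeros on $X$.

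The connection \eqref{local} is regular at $t_a=0$. So, the corresponding lift $h$ lies in $\cG(\C[[t_a]])$, and $d_i\varphi$ vanishes to order exactly $\mu_a(\alpha_i^\vee)$ at $x_a$. Finally, \eqref{degree} follows since $\deg\Omega^1=-2$.
\end{proof}

For $\lambda_a,\mu_a\in\dom$ $(1\leq a\leq m)$, consider the two conditions
\begin{itemize}
\item[(T1)] $\mu_a+\rho-\lambda_a\in\dom$ for all $a$, and
\item[(T2)] $\sum_a\lambda_a=2\rho+\sum_a\mu_a$.
\end{itemize}

\begin{Prop}\label{loop}
Assume (T1), (T2) and $\Inv(\mu_1,\dots,\mu_m)\neq0$. Then, there are a morphism $g:X\to\cG$ and elements $k_a\in\cG$ such that the Laurent expansion $g_a$ of $g$ at $x_a$ satisfies
\begin{equation}\label{cosets}
g_a\in k_a\,t_a^{-\lambda_a}\,\cG(\C[[t_a]]),\quad\text{for all }a.
\end{equation}
\end{Prop}

\begin{proof}
Take $\varphi$ as in Corollary \ref{curve}, and choose $k_a$ with $\varphi(x_a)=k_a\cB$. On a Zariski neighborhood of $x_a$, we can write $\varphi=k_an_a\cB$, where $n_a$ takes values in the unipotent radical of the opposite Borel subgroup and $n_a(x_a)=1$. Since $\varphi$ is horizontal,
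$$n_a^{-1}n_a'=\sum_iu_if_i,$$
where $u_i$ vanishes at $x_a$ to order $\mu_a(\alpha_i^\vee)$. By (T1), this order is at least $\lambda_a(\alpha_i^\vee)-1$.

We claim that $p_a:=t_a^{\lambda_a}n_at_a^{-\lambda_a}$ is regular at $x_a$. In the adjoint representation, write $n_a=\sum_\beta n_{a,\beta}$, where $n_{a,\beta}$ lowers weights by $\beta\in\sum_i\mathbb{Z}_{\geq0}\alpha_i^\vee$. Then, $n_{a,0}=1$, and for $\beta\neq0$,
$$n_{a,\beta}'=\sum_iu_i\,n_{a,\beta-\alpha_i^\vee}\,f_i,\qquad n_{a,\beta}(x_a)=0 .$$
By induction on the height of $\beta$, the function $n_{a,\beta}$ vanishes at $x_a$ to order at least $\lambda_a(\beta)$. Conjugation by $t_a^{\lambda_a}$ multiplies it by $t_a^{-\lambda_a(\beta)}$. This proves the claim, and we have
\begin{equation}\label{frame}
k_an_at_a^{-\lambda_a}=k_at_a^{-\lambda_a}p_a,\qquad p_a\in\cG(\C[[t_a]]).
\end{equation}

The local lifts of $\varphi$ to $\cG$ are the local sections of a principal $\cB$-bundle on $\PP^1$. Let $\mathcal{E}$ be the principal $\cB$-bundle which agrees with it over $X$, and for which the section \eqref{frame} extends across $x_a$, for each $a$. The line bundle associated to $\mathcal{E}$ by the character $-\alpha_i^\vee$ is
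$$\varphi^*\cL_i\Big(-\sum_a\lambda_a(\alpha_i^\vee)\,x_a\Big).$$
By \eqref{degree} and (T2), it has degree zero, so it is trivial.

Since $\cG$ is adjoint, the $\alpha_i^\vee$ form a basis of the character group of $\cB$. Hence, $\mathcal{E}$ admits a reduction to the unipotent radical of $\cB$. This group is an iterated extension of additive groups, and $H^1(\PP^1,\mathscr{O})=0$. So, $\mathcal{E}$ is trivial. A global section of $\mathcal{E}$ is a lift $g:X\to\cG$ of $\varphi$ with $g_a\in k_an_at_a^{-\lambda_a}\cB(\C[[t_a]])$. By \eqref{frame}, it satisfies \eqref{cosets}.
\end{proof}

\section{Construction of invariants from the basic representation}

Consider the affine Lie algebra $\cg((t))\oplus\C K$, where $K$ is central and
$$[x,y]=[x,y]_0+\Res_{t=0}\langle dx,y\rangle\,K,\quad\text{for }x,y\in\cg((t)).$$
Here, $[\cdot,\cdot]_0$ is the pointwise bracket. The loop group $\cG(\C((t)))$ acts on this Lie algebra by automorphisms fixing $K$, via
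\begin{equation}\label{Ad}
\widehat{\Ad}(h)x=\Ad(h)x+\Res_{t=0}\langle h^{-1}dh,x\rangle\,K .
\end{equation}

Let $L=V(\Lambda_0)$ be the basic representation. It is integrable of level one, and its highest weight vector $v$ is killed by $\cg[[t]]$. The group $\cG(\C[[t]])$ acts on $L$, compatibly with \eqref{Ad}, and fixes $v$.

The Lie algebra $\cg\otimes\C[X]$ acts on $L^{\otimes m}$ through the Laurent expansions at $x_1,\dots,x_m$. By the propagation of vacua (\cite{TUY}; see also \cite{Ku3}, Chapter 2), there is a linear form $\Psi$ on $L^{\otimes m}$ such that
\begin{equation}\label{block}
\Psi\left((\cg\otimes\C[X])\cdot L^{\otimes m}\right)=0,\qquad\Psi(v\otimes\cdots\otimes v)=1 .
\end{equation}

\begin{Thm}\label{transfer}
Let $\lambda_a,\mu_a\in\dom$ $(1\leq a\leq m)$ satisfy (T1) and (T2). If $\Inv(\mu_1,\dots,\mu_m)\neq0$, then
$$[V(\iota\lambda_1)\otimes\cdots\otimes V(\iota\lambda_m)]^{\cg}\neq0 .$$
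In particular, for simply-laced $\g$, we have $\Inv(\lambda_1,\dots,\lambda_m)\neq0$.
\end{Thm}

\begin{proof}
Take $g$ and $k_a$ as in Proposition \ref{loop}. Let $M_a$ be the vector space $L$, made into a $\cg$-module by letting $x\in\cg$ act as $\widehat{\Ad}(g_a^{-1})x$. By \eqref{Ad}, $x$ acts on $M_1\otimes\cdots\otimes M_m$ as the element $\Ad(g^{-1})x\in\cg\otimes\C[X]$ plus the scalar
$$-\sum_a\Res_{x_a}\langle dg\,g^{-1},x\rangle .$$
This scalar is zero by the residue theorem. So, by \eqref{block}, $\Psi$ is a $\cg$-invariant linear form on $M_1\otimes\cdots\otimes M_m$.

We claim that $v$ generates a copy of $V(\iota\lambda_a)$ in $M_a$. By \eqref{cosets}, $g_a^{-1}=q_at^{\lambda_a}k_a^{-1}$ with $q_a\in\cG(\C[[t]])$. The factor $q_a$ acts on $L$ and fixes $v$, while $k_a^{-1}$ twists the action of $\cg$ by an inner automorphism. Neither changes the isomorphism class of the submodule generated by $v$. So, for the claim, we may let $\cg$ act through $\widehat{\Ad}(t^{\lambda_a})$, which sends
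$$e_i\mapsto e_i\otimes t^{\lambda_a(\alpha_i^\vee)},\qquad f_i\mapsto f_i\otimes t^{-\lambda_a(\alpha_i^\vee)},\qquad y\mapsto y+\langle\lambda_a,y\rangle K\quad(y\in\h^*).$$
Since $\lambda_a$ is dominant and $K$ acts by $1$, the vector $v$ is a highest weight vector of weight $\iota\lambda_a$. The $f_i$ act by real root vectors, hence locally nilpotently. This proves the claim.

Thus, $\Psi$ restricts to an invariant linear form on $\bigotimes_aV(\iota\lambda_a)$. It is nonzero, since $\Psi(v\otimes\cdots\otimes v)=1$. The theorem follows by complete reducibility.
\end{proof}

\section{Main Theorem on Saturation}

We can now prove Theorem I of the Introduction, in the following more precise form.

\begin{Thm}\label{mainthm}
Let $\g$ be simply-laced, and let $\lambda_1,\dots,\lambda_s$ $(s\geq2)$ be regular dominant weights with sum in $Q$. Then, the following are equivalent:
\begin{itemize}
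\item[(a)] $\Inv(\lambda_1,\dots,\lambda_s)\neq0$.
\item[(b)] $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$.
\item[(c)] $\bigotimes_aV(\lambda_a-\rho)$ has a component $V(\kappa)$ with $\kappa\in\Pi^+((s-2)\rho)$.
\item[(d)] $\bigotimes_aV(\lambda_a-\rho)\otimes\bigotimes_{j\in I}V(\omega_j)^{\otimes(s-2)}$ has a nonzero invariant.
\end{itemize}
\end{Thm}

\begin{proof}
Clearly, (a) implies (b), and (b) implies (c) by Proposition \ref{small}. Since $\bigotimes_jV(\omega_j)$ is self-dual, (c) implies (d) by Corollary \ref{fundamental}.

Assume (d), and put $m=s+(s-2)\ell$. For $a\leq s$, set $\mu_a=\lambda_a-\rho$. For $a>s$, set $\lambda_a=0$, and let $\mu_a$ run through the fundamental weights, each taken $s-2$ times. Then, (T1) holds. So does (T2), since
$$\sum_{a=1}^m\mu_a=\sum_{a=1}^s\lambda_a-s\rho+(s-2)\rho=\sum_{a=1}^m\lambda_a-2\rho .$$
By (d), $\Inv(\mu_1,\dots,\mu_m)\neq0$. Hence, (a) follows from Theorem \ref{transfer}.
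\end{proof}

For arbitrary dominant weights, we get saturation up to a fixed translation.

\begin{Cor}\label{shift}
Let $\g$ be simply-laced, and let $\lambda,\mu,\nu\in\dom$ with $\lambda+\mu-\nu\in Q$. If $V(N\nu)\subset V(N\lambda)\otimes V(N\mu)$ for some $N\geq1$, then
$$V(\nu+2\rho)\subset V(\lambda+\rho)\otimes V(\mu+\rho).$$
\end{Cor}

\begin{proof}
We have $\Inv(N\rho,N\rho,2N\rho)\neq0$. By the semigroup property, the regular triple $(\lambda+\rho,\mu+\rho,\nu^*+2\rho)$ satisfies (b) of Theorem \ref{mainthm}, and its sum lies in $Q$.
\end{proof}

\begin{Thm}\label{F4}
Let $\g$ be of type $F_4$, and let $\lambda_1,\dots,\lambda_s$ $(s\geq2)$ be regular dominant weights. If $\Inv(N\lambda_1,\dots,N\lambda_s)\neq0$ for some $N\geq1$, then $\Inv(2\lambda_1,\dots,2\lambda_s)\neq0$.
\end{Thm}

\begin{proof}
In type $F_4$ every integral weight lies in $Q$. Proposition \ref{small}, Corollary \ref{fundamental} and Theorem \ref{transfer} all apply. So, the proof of Theorem \ref{mainthm} gives
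$$[V(\iota\lambda_1)\otimes\cdots\otimes V(\iota\lambda_s)]^{\cg}\neq0 .$$
The Lie algebra $\cg$ is again of type $F_4$, and the $\iota\lambda_a$ are regular dominant weights for it. We may therefore repeat the argument with $\cg$ in place of $\g$. For each $i$, exactly one of $\alpha_i$ and $\alpha_i^\vee$ is long. So, by \eqref{iota}, the composite of the two maps $\iota$ is multiplication by $2$.
\end{proof}

\begin{Rmk}
{\rm Regularity is needed in Proposition \ref{small}, where $\lambda_a-\rho$ must be dominant. Theorem \ref{transfer} also produces invariants for singular weights. However, (T1) and (T2) force at least two of the $\lambda_a$ to be positive on each simple coroot. So, Theorem \ref{transfer} alone cannot give the full saturation conjecture.}
\end{Rmk}

\section{Components for affine Lie algebras}

In this section, we work with the untwisted affine Kac-Moody Lie algebra of a simply-laced $\g$, and we follow the notation of \cite{JK}. In particular, the simple roots are $\alpha_0,\dots,\alpha_\ell$, the smallest positive imaginary root is $\delta$, and $\rho$ and $V(\lambda)$ refer to the affine Lie algebra.

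Let $\lambda,\mu$ be dominant integral weights of positive levels $l,m$, and let $h^\vee$ be the dual Coxeter number. The Goddard--Kent--Olive operator $L_0$ acts on a component $V(\nu)\subset V(\lambda)\otimes V(\mu)$ by the scalar
$$c(\nu)=\frac12\left(\frac{(\lambda|\lambda+2\rho)}{l+h^\vee}+\frac{(\mu|\mu+2\rho)}{m+h^\vee}-\frac{(\nu|\nu+2\rho)}{l+m+h^\vee}\right).$$
We use the following three facts from \cite{JK} (Proposition 5.1, Lemma 7.1 and Proposition 4.9, respectively).
\begin{itemize}
\item[(i)] The multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\mu)$ is the dimension of the space of $v\in V(\mu)_{\nu-\lambda}$ killed by $e_i^{\lambda(\alpha_i^\vee)+1}$ for all $i$.
\item[(ii)] $c(\lambda+\mu)\geq0$.
\item[(iii)] Suppose that $V(\nu)$ is a component, that no $V(\nu+k\delta)$ with $k>0$ is a component, and that $c(\nu)\neq0$. Then, $V(\nu-k\delta)$ is a component for all integers $k\geq0$.
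\end{itemize}

\begin{Cor}\label{affine}
Let $\lambda,\mu,\nu$ be dominant integral weights. Suppose that $\beta=\lambda+\mu-\nu$ is a nonzero sum of simple roots with support $J\subsetneq\{0,\dots,\ell\}$, and that $\lambda,\mu,\nu$ are positive on $\alpha_j^\vee$ for all $j\in J$. If $V(N\nu)\subset V(N\lambda)\otimes V(N\mu)$ for some $N\geq1$, then
$$V(\nu-k\delta)\subset V(\lambda)\otimes V(\mu),\quad\text{for all integers }k\geq0 .$$
\end{Cor}

\begin{proof}
Let $\g_J$ be the subalgebra generated by $\{e_j,f_j\}_{j\in J}$. It is a direct sum of finite-dimensional simply-laced simple Lie algebras. The weight space $V(\mu)_{\mu-\beta}$ lies in the irreducible $\g_J$-submodule generated by the highest weight vector, and it is killed by $e_i$ for $i\notin J$. By (i), which also holds for $\g_J$, the multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\mu)$ equals the corresponding multiplicity for $\g_J$. The same is true for $(N\lambda,N\mu,N\nu)$. Applying Theorem \ref{mainthm} to each simple factor of $\g_J$, we get $V(\nu)\subset V(\lambda)\otimes V(\mu)$.

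Since $J$ is proper, $\beta-k\delta$ has a negative coefficient for $k>0$. So, no $V(\nu+k\delta)$ with $k>0$ is a component. Finally, by (ii),
$$c(\nu)=c(\lambda+\mu)+\frac{(\beta\,|\,\lambda+\mu+\nu+2\rho)}{2(l+m+h^\vee)}>0 .$$
The corollary now follows from (iii).
\end{proof}

\end{document}
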